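\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
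\newcommand{\rhobar}{\overline{\rho}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title[Symmetric power functoriality over CM fields]{Symmetric power functoriality for $\GL_2$ over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $F$ be a CM or totally real field. We show that all symmetric powers of all cuspidal automorphic representations of $\GL_2(\A_F)$ are automorphic. Nothing is assumed at the infinite places, and Bianchi modular forms are included.

It follows that such representations are tempered at every finite place. We also show that the symmetric power $L$-functions of non-CM elliptic curves over CM fields are entire.
\end{abstract}
\maketitle
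\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\textbf{Context.} Let $\pi$ be a cuspidal automorphic representation of $\GL_2$ over a number field $F$. Langlands \cite{Lan70} conjectured that the local parameters $\Sym^n \rec(\pi_v)$ are those of an automorphic representation of $\GL_{n+1}(\A_F)$, and observed that the Ramanujan conjecture would follow. For arbitrary $F$ and $\pi$ this is known when $n \le 4$, by work of Gelbart--Jacquet, Kim--Shahidi and Kim \cite{GJ78,KS02,Kim03}.

Newton and Thorne proved the conjecture for all $n$ when $F = \Q$ and $\pi$ is regular algebraic with no supercuspidal component \cite{NT21a}. They then removed the local hypothesis \cite{NT21b}, and treated Hilbert modular forms of regular weight \cite{NT22}. Their arguments concern polarizable Galois representations. For regular algebraic $\pi$ over a CM field, where there is in general no polarization, the symmetric powers are known to be \emph{potentially} automorphic in weight $0$ \cite{ACC23} and in parallel weight \cite{BCGNT}.

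\textbf{Results of this paper.} We prove the following theorem.

\begin{introthm}\label{thm_A}
Let $F$ be a CM or totally real field, let $\pi$ be a unitary cuspidal automorphic representation of $\GL_2(\A_F)$, and let $n \geq 1$. There is an automorphic representation $\Sym^n \pi$ of $\GL_{n+1}(\A_F)$, an isobaric sum of unitary cuspidal representations, such that
\[ \rec((\Sym^n \pi)_v) \cong \Sym^n \rec(\pi_v) \]
at every finite place, and at every infinite place where $\pi_v$ is tempered. At any other infinite place the two sides have the same infinitesimal character.

If $\pi$ is a twist of a regular algebraic representation without CM, then $\Sym^n \pi$ is cuspidal and the isomorphism holds at every place.
\end{introthm}

\begin{introcor}\label{cor_B}
With $F$ and $\pi$ as in Theorem \ref{thm_A}, $\pi_v$ is tempered at every finite place $v$.
\end{introcor}

The previous general bound had exponent $7/64$ \cite{BB11}. For elliptic curves we need no modularity hypothesis:

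\begin{introcor}\label{cor_C}
Let $A$ be an elliptic curve without complex multiplication over a CM field. For every $n \geq 1$, the completed $L$-function $\Lambda(\Sym^n A, s)$ is that of a cuspidal automorphic representation of $\GL_{n+1}$, and so is entire.
\end{introcor}

Theorem \ref{thm_A} falls short of Langlands's conjecture in two respects. We do not treat arbitrary number fields. And we do not exclude non-tempered components at infinity, at which we determine only the infinitesimal character of the lift.

\textbf{Strategy.} Galois representations are never attached to $\pi$. They are used only for the representations by which $\pi$ is twisted. Theorem \ref{thm_A} is deduced from the following statement, whose terminology is explained in \S \ref{sec_families}.

\begin{introthm}\label{thm_D}
Let $F$ be a CM or totally real field, and let $\pi$, $\sigma$ be isobaric automorphic representations of $\GL_2(\A_F)$, $\GL_n(\A_F)$. Then $\pi \otimes \sigma$ is automorphic up to monodromy.
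\end{introthm}

This was known for $n \le 3$ \cite{Ram00,KS02}, and in some regular self-dual cases \cite{ADP}. It rests on two independent results. The first is a converse theorem. That of Cogdell and Piatetski-Shapiro \cite{CPS94} requires twists by all cusp forms of smaller degree. Ours requires twists of much larger degree, but only by regular algebraic, conjugate self-dual, cuspidal (RACSDC) representations. We call a family of local parameters \emph{admissible} if these twists have the expected analytic properties (Definition \ref{def_admissible}).

\begin{introthm}\label{thm_E}
Let $E$ be a CM field which is unramified over $E^+$ at all finite places, and let $\Pi$ be an admissible family over $E$. There is an isobaric automorphic representation which agrees with $\Pi$ at every finite place where $\Pi$ is unramified.
\end{introthm}

We average the functional equations against a Poincar\'e series on a large unitary group. One side becomes an additively twisted sum $\Theta$ of coefficients of $\Pi$. The other side is essentially empty unless the twist is close to a rational point of small height. As a distribution in the twist, $\Theta$ is therefore a sum of point masses at rational points. These masses are automorphic Hecke eigenfunctions. (For a different use of a trace formula in proving a converse theorem, see \cite{Ven02}.)

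The second result is a case of non-soluble base change. For modular forms over $\Q$ and their symmetric powers, results of this type are in \cite{Die15,CNT}.

\begin{introthm}\label{thm_F}
Let $K/E$ be a Galois extension of CM fields, and let $M > \max(5, [K:E])$ be prime. Let $\tau$ be a RACSDC representation of $\GL_M(\A_E)$ which is totally ramified at some place. Then $r_{\tau,\iota}|_{G_K}$ is associated to a RACSDC representation.
\end{introthm}

We join $\tau$ to an induced representation by a chain of congruences. The chain exists because the spectrum of a certain Hecke algebra is connected; that such connectedness should yield functoriality was proposed by Dieulefait and Pacetti \cite{DP15}. We obtain it from the uniqueness of orthogonal decompositions of definite lattices, due to Eichler and Kneser \cite{Kne54}. Since the primes in the chain are unknown, the level must be chosen so that a lifting theorem applies at every prime. For this we use Steinberg components in weight $0$, as in the potential automorphy theorems of \cite{BLGGT}, a variant of the good dihedral primes of \cite{KW09}, and the results of \cite{LLLM,Tho17}.

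Theorems \ref{thm_E} and \ref{thm_F} give non-soluble automorphic induction. By Brauer's theorem, potentially automorphic representations are then automorphic. This applies to tensor products $\tau \otimes \tau'$ of RACSDC representations. Theorem \ref{thm_E} now applies to $\pi \otimes \tau$, and then once more to $\pi \otimes \sigma$.

\textbf{Organization of this paper.} Definitions and two local lemmas are in \S \ref{sec_families}. Part I (\S\S \ref{sec_congruences}--\ref{sec_connected}) proves Theorem \ref{thm_F}, and Part II (\S\S \ref{sec_poincare}--\ref{sec_masses}) proves Theorem \ref{thm_E}. We deduce Theorem \ref{thm_D} in \S \ref{sec_tensor} and the remaining results in \S \ref{sec_sym}.

\textbf{Notation.} Our conventions for $\rec$, $r_{\pi,\iota}$, the cyclotomic character $\epsilon$ and weights are those of \cite{NT21a}. Thus weight $0$ in degree $M$ means Hodge--Tate weights $0, \dots, M-1$. CM fields are imaginary. We call a CM field $E$ \emph{unramified} if $E/E^+$ is unramified at all finite places, and a place \emph{split} if it is split in $E/E^+$. ``Steinberg'' means an unramified twist of the Steinberg representation.

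We use freely soluble base change and induction \cite{AC89}, soluble descent \cite[Lemma 2.2.2]{BLGGT}, and temperedness and local-global compatibility for RACSDC representations \cite{Car12,Car14}. For base change and descent between unitary groups and $\GL_M$ see \cite[\S 5]{Lab11} and \cite[\S 3.3]{CHT}.

\section{Families of parameters}\label{sec_families}

A \emph{family} $\Pi$ of rank $N$ over a number field is a collection of $N$-dimensional Langlands parameters $\Pi_v$, one for each place. We require that almost all be unramified, with Frobenius eigenvalues of absolute value between $q_v^{-c}$ and $q_v^c$ for a fixed $c$. Isobaric representations are regarded as families. Tensor products, restriction and induction are formed place by place.

For $v$ finite, write $\Pi_v \approx \Pi'_v$ if the underlying representations of the Weil group are isomorphic. If both are parameters of generic representations, this implies $\Pi_v \cong \Pi'_v$ \cite{Zel80}. For $v$ infinite, write $\Pi_v|_{\C^\times} = \oplus z^{a_i} \overline{z}^{b_i}$; then $\approx$ means equality of the multisets $\{a_i\}$ and of the multisets $\{b_i\}$. We say that $\Pi$ is \emph{automorphic up to monodromy} if there is an isobaric $\Pi'$ with $\Pi'_v \approx \Pi_v$ for all $v$, and $\Pi'_v \cong \Pi_v$ at all finite $v$ where $\Pi_v$ is unramified.

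Let $L(s,\Pi)$ be the Euler product over the finite places. We call $\Pi$ \emph{nice} if $L(s,\Pi)$ and $L(s,\Pi^\vee)$ are entire, of polynomial growth in vertical strips, and
\[ L(s,\Pi) = \prod_{v | \infty} \gamma(s,\Pi_v,\psi_v) \prod_{v \nmid \infty} \varepsilon(s,\Pi_v,\psi_v) \cdot L(1-s,\Pi^\vee). \]
If $\sigma, \sigma'$ are isobaric, then $\sigma \otimes \sigma'$ satisfies this functional equation. It is nice if no cuspidal constituent of $\sigma$ has the same degree as one of $\sigma'$. If $\sigma, \sigma'$ are unitary and cuspidal, a partial $L$-function of $\sigma^\vee \otimes \sigma'$ has a simple pole at $s=1$ when $\sigma \cong \sigma'$, and otherwise is finite and non-zero there. See \cite{Cog04} for these facts.

\begin{defn}\label{def_admissible}
Let $E$ be a CM field. A RACSDC representation $\tau$ of odd prime degree $M$ is \emph{totally ramified} at $v$ if $v$ is split, $v \nmid M$, and $\tau_v$ is irreducible on the inertia group.

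A family $\Pi$ over $E$ is \emph{admissible} if there is a finite set $S$ of places with the following property. For every large prime $M$ there is $C$ such that $\Pi \otimes \tau \otimes \chi$ is nice whenever $\chi$ is a Hecke character of finite order, and $\tau$ is RACSDC of degree $M$, totally ramified at a place outside $S$, with Hodge--Tate weights at each embedding at least $C$ apart.
\end{defn}

\begin{lemma}\label{lem_arch}
Let $E$ be a CM field. Let $\delta$ be a $\Z$-linear combination of families $\Ind_{L/E}(\sigma \otimes \sigma')$ with $\sigma, \sigma'$ isobaric. If $\delta_v = 0$ for almost all $v$, then $\delta_v \approx 0$ for $v | \infty$.
\end{lemma}
\begin{proof}
The functional equations give $\prod_v \gamma(s, \delta_v \otimes \chi_v, \psi_v) = 1$ for each Hecke character $\chi$. For the standard $\psi_v$ we have
\begin{equation}\label{eq_gamma}
\gamma(s, z^a \overline{z}^b, \psi_v) = i^{a-b} (2\pi)^{2s+a+b-1} \Gamma(1-s-b)/\Gamma(s+a).
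\end{equation}
Divide the identity at $s$ by the identity at $s+1$. The infinite places contribute a rational function, with a factor $(s+a)(s+b)$ for each character. The finite places contribute a function tending exponentially fast to a constant as $s \to +\infty$. So the rational function is constant. Taking $\chi_v = (z/\overline{z})^{m_v}$, with the integers $\pm m_v$ far apart, separates the places and separates the $a$'s from the $b$'s.
\end{proof}

Formula (\ref{eq_gamma}) also shows that at a complex place the $\gamma$-factors of all twists of $\Pi_v$ depend only on its class under $\approx$.

\begin{lemma}\label{lem_finite}
Let $E$ be an unramified CM field, and let $\Pi = \sigma \otimes \sigma'$ be admissible, with $\sigma, \sigma'$ isobaric. Suppose that an isobaric $\Pi'$ agrees with $\Pi$ almost everywhere. Then $\Pi_v \approx \Pi'_v$ at all infinite places and all split finite places.
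\end{lemma}
\begin{proof}
Put $\delta = \Pi - \Pi'$. Lemma \ref{lem_arch} treats the infinite places. Let $v$ be split and let $\rho$ be an irreducible representation of $W_{E_v}$. Choose a character $\xi$ so ramified that $\delta_v \otimes \xi$ has no unramified constituent. There is a $\tau$ as in Definition \ref{def_admissible} with $\tau_v|_{W_{E_v}}$ in the inertial class of $\rho^\vee \oplus \xi \oplus \dots \oplus \xi$. Indeed, on a definite unitary group one can prescribe the weight and the types at two split places, if the level elsewhere is small enough.

Choose $\chi$ unramified at $v$ and highly ramified at the other finite places where $\delta \neq 0$. Comparing functional equations shows that $\gamma(s, \delta_v \otimes \tau_v \otimes \chi_v, \psi_v)$ has no zeros or poles. If $f(\alpha)$ is the multiplicity in $\delta_v \otimes \tau_v \otimes \chi_v$ of the unramified character with eigenvalue $\alpha$, this says $f(\alpha) = f(q_v \alpha)$. So $f = 0$, and $\rho$ has multiplicity zero in $\delta_v$.
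\end{proof}

\section*{Part I: Base change}

In \S\S \ref{sec_congruences}--\ref{sec_connected} we fix $K/E$ and $M = 2r+1$ as in Theorem \ref{thm_F}. A RACSDC representation $\sigma$ of degree $M$ over a CM extension $E'/E$ is called \emph{good} if $r_{\sigma,\iota}|_{G_{KE'}}$ is associated to a RACSDC representation. This does not depend on $\iota$, and is preserved by $\mathrm{Aut}(\C)$. Note that an irreducible representation of dimension $M$ stays irreducible on a normal subgroup of index less than $M$: otherwise it would embed in the induction of a character.

\section{Congruences}\label{sec_congruences}

Call two local $p$-adic Galois representations \emph{potentially connected} if, on some open subgroup, they satisfy the relation $\sim$ of \cite[\S\S 1.3--1.4]{BLGGT}. (At a $p$-adic place they are required to be potentially crystalline.) The choice of lattices does not matter. Indeed, two bases are joined by a connected affinoid in $\GL_M$, and the corresponding conjugates of a representation are all trivial modulo $p$ on a small open subgroup.

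The next result is \cite[Theorem 5.1]{Tho17} in odd degree, combined with soluble base change.

\begin{theorem}\label{thm_minimal}
Let $p$ be any prime and $\sigma$ a RACSDC representation of degree $M$ over a CM field $L$. Let $\rho : G_L \to \GL_M(\overline{\Q}_p)$ be almost everywhere unramified, with $\rho^c \cong \rho^\vee \epsilon^{1-M}$ and $\rhobar \cong \overline{r}_{\sigma,\iota}$. Suppose that $\rhobar(G_{L(\zeta_p)})$ is adequate, and that $\rho$ and $r_{\sigma,\iota}$ are potentially connected at every finite place. Then $\rho$ is automorphic.
\end{theorem}

The following pairs are potentially connected \cite[\S\S 1.3--1.4]{BLGGT}:
\begin{itemize}
\item away from $p$, two potentially unramified representations, or two Steinberg representations;
\item two ordinary crystalline representations with the same regular weights;
\item two Fontaine--Laffaille representations with the same weights and reduction.
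\end{itemize}
We need one more case. Let $x \in (\Q/\Z)^M$ have order $T$ and distinct coordinates. Suppose that $p^2 \equiv 1 \bmod T$ and that multiplication by $p$ permutes the coordinates of $x$. A \emph{type of shape $x$} is a tame inertial type $\oplus_i \omega_2^{(p^2-1) k x_i}$ for $\Q_p$, with $k$ prime to $T$ and $\omega_2$ the fundamental character of niveau $2$. Given a polynomial $P$, call $x$ \emph{generic} if $P$ is non-zero at the representative in $[0,1)^M$ of each such $kx$.

\begin{lemma}\label{lem_types}
There is a non-zero $P \in \Z[X_1, \dots, X_M]$ with the following property. Let $x$ be generic and let $p$ be large in terms of $x$. Then two potentially crystalline representations of $G_{\Q_p}$ with Hodge--Tate weights $0, \dots, M-1$, the same type of shape $x$, and the same semisimplified reduction are potentially connected.
\end{lemma}
\begin{proof}
Choose lattices with semisimple reduction. They define points of one potentially crystalline lifting ring $R$. By \cite[Theorem 7.3.2]{LLLM} there are non-zero polynomials $P_e$, independent of $p$, with the following property. Suppose that the coefficient ring has ramification index $e$, and that the type has a lowest alcove presentation $(w,\mu)$ with $P_e(\mu) \not\equiv 0 \bmod p$. Then $R$ is a domain, and up to formal variables it is a completed local ring of a local model $M(\eta, \nabla_{\mathbf{a}})$.

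This model is the flat closure of a subvariety of an affine Grassmannian whose degree is bounded in terms of $M$. Hence the multiplicity of the special fibre of $R$ is at most some $C = C(M)$, and so is the number of geometric components of $R$. Each component is then defined over an extension of degree at most $C$. Starting from unramified coefficients, we conclude that $R$ is geometrically irreducible if $\prod_{e \le C} P_e(\mu) \not\equiv 0$.

Let $y \in [0,1)^M$ represent $kx$, and define $i'$ by $p y_{i'} \equiv y_i \bmod \Z$. The $p$-adic digits of the exponents $(p^2-1) y_i$ are the integers $p y_{i'} - y_i$. These are far apart for large $p$, and congruent to $-y_i$ modulo $p$. We obtain $\mu$ by ordering them and subtracting $\eta = (M-1, \dots, 0)$. So we may take $P(y) = \prod_{e \le C} \prod_{w \in S_M} P_e(-wy-\eta)$.
\end{proof}

At large primes we can change the local behaviour freely.

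\begin{lemma}\label{lem_lifts}
Let $\sigma$ be RACSDC of degree $M$ over $E'$. Let $l > 2(M+1)$ be a prime such that $[E'(\zeta_l):E'] = l-1$ and $\rhobar = \overline{r}_{\sigma,\iota}$ is irreducible on $G_{E'(\zeta_l)}$. Let $S$ be a finite $c$-stable set of split places, containing those above $l$ and those where $\sigma$ ramifies. Choose local lifts $\rho_v$ of $\rhobar$ for $v \in S$, compatibly with conjugate duality. Suppose that at the places above $l$ either
\begin{enumerate}
\item $r_{\sigma,\iota}$ and the $\rho_v$ are potentially diagonalizable of regular weight; or
\item $\sigma$ is $\iota$-ordinary, and the $\rho_v$ are semistable and ordinary of regular weight.
\end{enumerate}
Then $\rhobar$ has a RACSDC lift $\sigma'$, unramified outside $S$, which for each $v \in S$ lies on a component of the local lifting ring containing $\rho_v$. Moreover, $\sigma'$ is good if and only if $\sigma$ is.
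\end{lemma}
\begin{proof}
Existence is \cite[Theorem 4.4.1]{BLGGT} in case (1). In case (2) the global deformation ring for the chosen components has positive dimension by \cite[Proposition 1.5.1]{BLGGT}, and is finite by \cite[Theorem 2.4.2]{BLGGT}. Its points are automorphic by \cite[Theorem 2.4.1]{BLGGT}. The last assertion is \cite[Theorem 4.2.1]{BLGGT} or \cite[Theorem 2.4.1]{BLGGT} over $KE'$.
\end{proof}

The inertial type of $\sigma'_v$ is that of $\rho_v$. If $\rho_v$ is Steinberg then so is $\sigma'_v$, because $\sigma'_v$ is generic.

\section{Raising the level}\label{sec_level}

We now construct a set $\cS$ of automorphic representations. It will contain a representation $\sigma_1$ which is good if and only if $\tau$ is, and a good representation $\sigma_2$.

\subsection{The base field} Put $\tau_1 = \tau$. Let $\tau_2$ be a RACSDC representation induced from a Hecke character of a cyclic CM extension of degree $M$. We take the extension totally ramified at a split place not dividing $M$, and the conjugates of the character distinct on inertia there; see \cite[\S A.2]{BLGGT} for existence. Then $\tau_2$ is totally ramified at that place, and is good.

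Choose a large prime $l$, so that the $l$-adic representations of the $\tau_i$ are Fontaine--Laffaille and their reductions $\rhobar_i$ are irreducible on inertia at the totally ramified places. Let $k$ be a field of definition of both $\rhobar_i$, and put $d = \# \GL_M(k)$. Let $E_\infty$ be the compositum of the cyclotomic $\Z_q$-extensions of $E$ for $q | d$. The $\rhobar_i$ are irreducible over $E_\infty(\zeta_l)$. Otherwise, by Clifford theory, they would be reducible over its maximal pro-$M$ subextension, which is unramified outside $Ml$.

Let $\Sigma'$ consist of the primes which are at most $2M^2$, divide $d$, ramify in $K$, or lie below a ramified place of some $\tau_i$. Choose a soluble CM extension $E'/E$ in which all places above $\Sigma'$ are split, and the $\rhobar_i$ and $\overline{\epsilon}$ are trivial at those places. We take it linearly disjoint from the compositum of $E_\infty(\zeta_l)$ and the fields cut out by the $\rhobar_i$. This is possible because that compositum has only finitely many minimal subextensions.

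Let $\Sigma_0$ be the union of $\Sigma'$ and the primes ramified in $E'$. Let $E_1$ be the compositum of $E'$ with a high finite layer of $E_\infty$, so that at the places above $\Sigma_0 - \Sigma'$ the residue degree of $E_1^+/(E')^+$ is divisible by $d$. Then $E_1$ is an unramified CM field, and $\Sigma_0$ contains all primes ramified in $KE_1$. Every place above $\Sigma_0$ is split, and the $\rhobar_i$ and $\overline{\epsilon}$ are trivial there.

\subsection{The Steinberg primes}\label{subsec_steinberg} We use repeatedly the following remark. If the leading form of a polynomial $P'$ is non-zero at an integer vector $c$, and $t$ is a large prime, then $P'(kc/t + n) \neq 0$ for all $k$ prime to $t$ and all $t$-integral vectors $n$.

Write $\Q^M = V^- \oplus V^+$, where $V^-$ consists of the vectors $(b_1, -b_1, \dots, b_r, -b_r, 0)$ and $V^+$ of the vectors $(c_1, c_1, \dots, c_r, c_r, c_M)$. Regard $P$ as a polynomial on $V^+$ with coefficients in $\Q[V^-]$. Fix an integer vector $b \in V^-$, with distinct coordinates, at which the leading form of some non-zero coefficient does not vanish.

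Fix a split place $u$ of $E_1^+$ not above $\Sigma_0$. Let $\mathcal{X}$ be the finite set of monic polynomials of degree $M$ over $E_1$ whose roots have absolute value $1$ at all infinite places, are integral away from $u$, and have valuation at least $-1$ above $u$.

Choose large distinct primes $s = s_1, s_2, s_3, s_4$ and elements $\alpha_i \in \cO_{E_1}$ of norm $s_i$. We require each $s_i$ to split completely in a number field containing $E_1(\zeta_l, \zeta_{2 \cdot M!})$, the fields cut out by $\rhobar_1, \rhobar_2$, and the roots of the members of $\mathcal{X}$. The conjugates of the $\alpha_i$ are multiplicatively independent.

We choose $\alpha_4$ last. For $T \geq 1$, let $\mathfrak{B}(T)$ be the finite set of primes $p$ such that some non-trivial monomial in the conjugates of $\alpha_1, \alpha_2, \alpha_3$, with exponents at most $10 M^3 T^2$ in absolute value, is congruent to $1$ modulo a prime above $p$. We require $\alpha_4 \equiv 1$ modulo every prime in $\Sigma_0 \cup \mathfrak{B}(1)$.

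Put $\Sigma = \Sigma_0 \cup \{s_1, \dots, s_4\}$. Apply Lemma \ref{lem_lifts} modulo $l$, first in case (1) to reach an ordinary representation and then in case (2). This replaces $\tau_1, \tau_2$ by representations $\sigma_1, \sigma_2$ over $E_1$ of weight $0$, Steinberg above $\Sigma$ and unramified elsewhere. The required local lifts are unramified twists of symmetric powers of Tate curves.

\subsection{The first type} Call $c \in \Z^M$ \emph{unbalanced} if $M \sum_{i \in I} c_i \neq |I| \sum_i c_i$ for every proper non-empty subset $I$. Choose an unbalanced $c$, with distinct coordinates, at which the leading form of $P$ is non-zero. Choose a large prime $t_0$, split in $E_1$, modulo which $\sigma_1$ and $\sigma_2$ are irreducible over $E_1(\zeta_{t_0})$ \cite[Proposition 5.3.2]{BLGGT}. Then $x_0 = c/t_0$ is generic.

By Kummer theory and the Chebotarev theorem there is a large prime $p_0 \notin \mathfrak{B}(t_0)$, split completely in $E_1(\zeta_{t_0})$, with a place $w_0 | p_0$ such that
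\begin{equation}\label{eq_kummer}
\begin{gathered}
\text{the $\alpha_i$ are $t_0$-th powers modulo $w_0^c$, and they all have} \\
\text{the same non-trivial $t_0$-th power residue symbol at $w_0$.}
\end{gathered}
\end{equation}
Apply Lemma \ref{lem_lifts}(1) modulo $t_0$ to give $\sigma_1, \sigma_2$ the same type of shape $x_0$ at $w_0$. Here and below the conditions at the other places are left unchanged.

The local lift exists for the following reason. Lift each Jordan block of Frobenius to multiplication by $X$ on $\overline{\Z}_{t_0}[X]/\prod (X - a_i)$, where the $a_i - a_j$ have very small positive valuation. Let a generator of tame inertia act by the polynomial interpolating the required roots of unity at the $a_i$. This polynomial is integral and reduces to $1$.

\subsection{The second type} Let $L_\Sigma$ be the compositum of the extensions of $E_1$ of degree at most $M$ unramified outside $\Sigma$. Since $s \equiv 1 \bmod 2 \cdot M!$, there is an element $g$ of an inertia group above $s$ which is trivial on $L_\Sigma$, inverts $\zeta_s$, and acts semisimply in the mod $s$ representations of $\sigma_1$ and $\sigma_2$. Its eigenvalues there are $1, -1, 1, \dots, 1$, because the $\sigma_i$ are Steinberg of weight $0$ at $s$.

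Choose a large prime $t_1$, an unbalanced $c' \in V^+$ in general position, and a large prime $t_2$, with $t_1, t_2$ split in $E_1$. By the remark in \S \ref{subsec_steinberg}, applied first on $V^-$ and then on finitely many translates of $V^+$, the vector
\[ x_1 = b/s + (0, \dots, 0, 1)/t_1 + c'/t_2 \]
is generic. Choose a large prime $p_1 \notin \mathfrak{B}(s t_1 t_2)$, split completely in $E_1(\zeta_{t_1 t_2})$, and a place $w_1 | p_1$ such that:
\begin{itemize}
\item Frobenius at $w_1$ acts as $g$ on $L_\Sigma(\zeta_s)$ and in the two mod $s$ representations;
\item the $\alpha_i$ are $t_1$-th powers modulo $w_1$ and $w_1^c$, and (\ref{eq_kummer}) holds for $(t_2, w_1)$.
\end{itemize}
These conditions are independent, as $t_1 t_2$ is prime to the degrees of the fields in the first.

We apply Lemma \ref{lem_lifts} three more times, modulo $s$ (in case (2)), $t_1$ and $t_2$, to introduce the three summands of $x_1$ in turn at $w_1$. Modulo $s$, the local representation is the sum of a character and of $r$ representations induced from the unramified quadratic extension, so the required lift exists. In the other two steps we twist these $r+1$ blocks by tame characters. The irreducibility that is needed is proved in Lemma \ref{lem_irred}.

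Let $\cS$ be the set of RACSDC representations of $\GL_M(\A_{E_1})$ of weight $0$ which are Steinberg above $\Sigma$, have types of shapes $x_0, x_1$ at $w_0, w_1$, and are unramified away from these places and their conjugates. We end with $\sigma_1, \sigma_2 \in \cS$ having the same types.

\begin{lemma}\label{lem_irred}
Let $\sigma \in \cS$ and let $p$ be any prime. Alternatively, let $\sigma$ be the input to one of the last three steps and let $p \in \{s, t_1, t_2\}$. Then $\rhobar = \overline{r}_{\sigma,\iota}$ is irreducible. If $p \notin \Sigma_0$, it is irreducible on $G_{E_1(\zeta_p)}$.
\end{lemma}
\begin{proof}
Let $T$ be the order of $x_j$ if $p = p_j$, and let $T = 1$ otherwise. Suppose $p \notin \Sigma_0$, and let $\chi$ be a tame inertial character of $\rhobar$ at a place above $p$. Then $\chi^{T^2}$ is a product of fundamental characters with exponents in an interval of length $T^2 M$ containing $0$. At crystalline places this is Fontaine--Laffaille theory, and at Steinberg places it is clear. At $w_j$ and $w_j^c$ it is Caruso's theorem \cite{Crs08} over a tame extension of ramification index $T$.

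Suppose that $\rhobar$ has a subrepresentation $\rhobar'$ of dimension $k$, with $0 < k < M$. Consider the idele class character
\[ \xi = (\det \rhobar')^M (\det \rhobar)^{-k}. \]
At a Steinberg place $v \nmid p$ it is unramified, and its value on a uniformizer is $q_v^j$ with $|j| \le M^3$. Evaluate $\xi$ on an $\alpha_i$ prime to $p$. Those of the places $w_0, w_1, w_0^c, w_1^c$ which are prime to $p$ contribute a root of unity $\zeta$, independent of $i$. Since $c$ and $c'$ are unbalanced, (\ref{eq_kummer}) shows that the order of $\zeta^{T^2}$ is divisible by $t_0$ or $t_2$.

If $p \in \Sigma_0 \cup \mathfrak{B}(1)$, take $i = 4$. All other places contribute $1$, which is a contradiction. Otherwise we obtain congruences
\[ \zeta^{T^2} \prod_{\jmath : E_1 \to \overline{\Q}_p} \jmath(\alpha_i)^{m_{\jmath,i}} \equiv 1, \qquad |m_{\jmath,i}| \le 10 M^3 T^2, \]
for at least two values of $i \le 3$. Divide one by the other. As $p \notin \mathfrak{B}(T)$, all the exponents vanish, and again we have a contradiction.

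Finally, suppose $p \notin \Sigma_0$ and that $\rhobar$ is reducible on $G_{E_1(\zeta_p)}$. Then $\rhobar \cong \rhobar \otimes \eta$ for a character $\eta$ of order $M$, totally ramified above $p$. On inertia $\eta$ is a ratio of two characters $\chi$ as above. As $p - 1 > T^2 M^2$, the relation $\eta^M = 1$ forces $\eta^{T^2} = 1$ there. This is absurd, since $T$ is prime to $M$.
\end{proof}

\begin{lemma}\label{lem_adequate}
For every $\sigma \in \cS$ and every $p$, the group $\overline{r}_{\sigma,\iota}(G_{KE_1(\zeta_p)})$ is adequate. Moreover, $\sigma$ has no non-trivial self-twist.
\end{lemma}
\begin{proof}
If $p \notin \Sigma_0$, the group is irreducible and $p > 2(M+1)$, which suffices \cite[Theorem 1.1]{GHT17}. Let $p \in \Sigma_0$ and $H = \overline{r}_{\sigma,\iota}(G_{E_1})$.

If $H$ is imprimitive, it permutes $M$ lines. This permutation representation is unramified outside $\Sigma$, because $s$ and the $t_i$ exceed $M$. It is therefore trivial on the decomposition group at $w_1$. But that group has irreducible constituents of dimension $2$. So $H$ is primitive, and in particular $\sigma$ has no self-twist.

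Inertia at $w_1$ provides a pseudo-reflection of order $t_1$ in $H$. The normal subgroup that it generates is irreducible, by Clifford theory. It is also primitive, since otherwise all its generators would be diagonal. By \cite{Wag78,ZS81}, $H$ therefore normalizes and contains a conjugate of $\SL_M(\F_q)$ or $\SU_M(\F_q)$, where $t_1 | q^2-1$. This quasi-simple group lies in the image of $G_{KE_1(\zeta_p)}$, with index prime to $p$. Such groups are adequate when $q$ is large \cite[\S\S 10--11]{GHT17}, and $q$ is large because $t_1$ is.
\end{proof}

\section{Connectedness of the Hecke algebra}\label{sec_connected}

\begin{prop}\label{prop_congruent}
Let $\sigma, \sigma' \in \cS$ have the same types, and suppose that $\overline{r}_{\sigma,\iota} \cong \overline{r}_{\sigma',\iota}$ for some $p$ and $\iota$. If $\sigma$ is good, so is $\sigma'$.
\end{prop}
\begin{proof}
If $p \notin \Sigma$, apply Theorem \ref{thm_minimal} over $KE_1$, using Lemmas \ref{lem_types} and \ref{lem_adequate}.

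If $p \in \Sigma$, both representations are $\iota$-ordinary. Consider Hida's ordinary Hecke algebras for definite unitary groups over $E_1^+$ and $(KE_1)^+$; see \cite[\S 2]{Ger19} and \cite[\S 4]{Tho15}, where the construction works for every $p$. We use division algebras ramified above $\Sigma - \{p\}$, principal congruence level above $w_0, w_1$, and maximal level at the other places prime to $p$. These algebras are finite and torsion-free over their Iwasawa algebras. Points of dominant algebraic weight are classical, and they are crystalline if the weight is strictly dominant.

Choose a component $Y$ of the first through $\sigma'$, and a component $Y_K$ of the second through the base change of $\sigma$. The points of $Y$ of strictly dominant algebraic weight $p$-adically close to $0$ are Zariski dense. For each of them, $Y_K$ has a point of the corresponding weight, and over $KE_1$ the two are potentially connected everywhere. By Theorem \ref{thm_minimal}, each of these points of $Y$ restricts to a point of the second Hecke algebra. This is a Zariski closed condition, so it holds for $\sigma'$. The resulting point has weight $0$ and is therefore classical.
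\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_F}]
We must show that $\sigma_1$ is good. Let $G/E_1^+$ be the definite unitary group of a division algebra of degree $M$ ramified exactly above $\Sigma$, quasi-split at the other finite places. It exists because $M$ is odd. Let $\mathcal{K} \subset G(\A_{E_1^+}^\infty)$ be maximal compact, and hyperspecial outside $\Sigma$. Let $W$ be the tensor product of the Deligne--Lusztig representations of $\GL_M(\F_{p_0})$ and $\GL_M(\F_{p_1})$ corresponding to the types of $\sigma_1$ and $\sigma_2$. It is irreducible on the product of the special linear groups.

Realize $W$ on a lattice over the integers $\cO$ of a cyclotomic field. Let $\Lambda$ be the lattice of algebraic modular forms of level $\mathcal{K}$ and type $W$. It is the orthogonal sum of its fibres over the finitely many double cosets, for a positive definite form over $\Z$. Let $\T$ be the $\cO$-algebra generated by the unramified Hecke operators at split places. It is commutative and stable under adjoints. Its eigensystems come from $\cS$, and include $\sigma_1$ and $\sigma_2$.

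By Proposition \ref{prop_congruent}, the good components of $\operatorname{Spec} \T$ do not meet the others. They are therefore cut out by a self-adjoint idempotent $e \in \T$. Call a non-zero vector of $\Lambda$ indecomposable if it is not a sum of two non-zero orthogonal vectors. Such vectors generate $\Lambda$. Each lies in a single fibre, and in one of $e\Lambda$, $(1-e)\Lambda$. So $e$ preserves every fibre.

Let $k$ run over representatives for $\mathcal{K}_u \diag(\varpi, 1, \dots, 1) \mathcal{K}_u / \mathcal{K}_u$. Suppose that $\gamma g k \in g k' \mathcal{K}$ with $\gamma \in G(E_1^+)$. Then the characteristic polynomial of $\gamma$ lies in $\mathcal{X}$. It splits above $s$, where $\gamma$ lies in a division algebra. So $\gamma$ is central, and hence $k = k'$. Thus the points $gk$ lie in distinct double cosets, and all stabilizers are equal to the same central group. This group acts trivially on $W$, as $\Lambda \neq 0$.

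We can therefore write $(e\phi)(g) = \mathfrak{e}(g) \phi(g)$, with $\mathfrak{e}(g)$ an idempotent endomorphism of the coefficient space. Since $e$ commutes with $\phi \mapsto \sum_k \phi(\cdot\, k)$, we have $\mathfrak{e}(gk) = \mathfrak{e}(g)$ for all $g$ and all choices of $k$. So $\mathfrak{e}$ is right invariant under $G(E^+_{1,u})$. By strong approximation it is invariant under the finite adelic points of the derived group. By Schur's lemma it is then a scalar function of the determinant.

Expand $\mathfrak{e} = \sum_\eta a_\eta \, \eta \circ \det$ in characters, and let $\phi$ be an eigenform belonging to $\sigma_2$. The forms $(\eta \circ \det) \phi$ are linearly independent, by Lemma \ref{lem_adequate}. Since $\mathfrak{e} \phi = \phi$, we get $\mathfrak{e} = 1$. So $\sigma_1$ is good.
\end{proof}

\section*{Part II: A converse theorem}

In \S\S \ref{sec_poincare}--\ref{sec_masses}, $E$ is an unramified CM field, $F = E^+$, $\A = \A_E$ and $\psi = \psi_\Q \circ \tr_{E/\Q}$. We fix an admissible family $\Pi$ of rank $N$, with its set $S$. We also fix a split finite place $v_0$ of $F$ not below $S$, and an odd prime $p$ not below $v_0$, split completely in $E$, above which $\Pi$ is unramified. Let $S_0$ be the set of places of $E$ above $\infty$ and $v_0$.

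\section{Poincar\'e series}\label{sec_poincare}

Let $\cP \subset \GL_{N+1}$ be the mirabolic subgroup. We write its elements as $n(b)h$, with $b$ a column vector and $h \in \GL_N$. Let $U_N \subset \GL_N$ and $U_{N+1} \subset \cP$ be the upper unitriangular groups, with their usual characters $\psi$. With normalized absolute values, put
\[ \|h\| = \prod_v \max_{i,j} (|h_{ij}|_v, |(h^{-1})_{ij}|_v), \qquad \hgt(b) = \prod_v \max(1, |b_1|_v, \dots, |b_N|_v). \]
For an adelic vector $y$, put $\|y\| = \prod_v \max_i |y_i|_v$. This is at least $1$ if $y$ is rational and non-zero.

Let $v \notin S_0$, and let $\mathfrak{d}$ be the different of $E$. Put $\Lambda_v = \oplus_{i=1}^N \mathfrak{d}_v^{i-N-1} e_i$. Define a diagonal $N \times N$ matrix $A_v$, possibly singular, by $L(s,\Pi_v) = \det(1 - A_v q_v^{-s})^{-1}$ if $v \nmid p$, and by $A_v = 0$ if $v | p$. Let $W_v$ be the function on $\cP(E_v)$ determined by the following conditions:
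\begin{itemize}
\item it is left equivariant under $(U_{N+1}, \psi^{-1})$ and right invariant under $\mathrm{Aut}(\Lambda_v)$;
\item $W_v(\varpi^\lambda) = \delta_B^{1/2}(\varpi^\lambda) s_\lambda(A_v)$ if $\lambda \in \Z^N$ is a partition, where $s_\lambda$ is the Schur polynomial, and $W_v(\varpi^\lambda) = 0$ otherwise.
\end{itemize}
Put $W^{S_0} = \prod_{v \notin S_0} W_v$. The purpose of this section is to prove the following estimate.

\begin{prop}\label{prop_key}
Let $A > 0$. There is a function $\cB$ on $\cP(E_{S_0})$ such that
\[ \Theta(x) = \sum_{\gamma \in U_N(E) \backslash \GL_N(E)} \cB(\gamma x) W^{S_0}(\gamma x) \]
is a non-zero continuous function on $\cP(E) \backslash \cP(\A)$, with the following properties.
\begin{enumerate}
\item It is right invariant under an open subgroup of $\cP(\A^\infty)$, and $\Theta(n(b)h)$ is bounded by a polynomial in $\|h\|$.
\item $\Theta(n(b)h) \ll X^{-A}$ whenever $\|h\| \le X$ and $\hgt(h^{-1}(b - \rho)) \geq X^{1/1000}$ for all $\rho \in E^N$.
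\end{enumerate}
\end{prop}

\subsection{The unitary group} Fix a large prime $M = 2r+1$ with
\[ r - N > 3000 N (N^2+N+1). \]
Let $G$ be the unitary group of $V = E^M$ with $\langle e_i, e_j \rangle = \delta_{i+j,M+1}$, and let $Z$ be its centre. Put $V_i = \langle e_1, \dots, e_i \rangle$. Let $U$ be the upper unitriangular subgroup, with the character $\psi(n_{12} + \dots + n_{r,r+1})$. Embed $\GL_{N+1}$ in $G$ by letting it act on $V_{N+1}$, dually on the last $N+1$ basis vectors, and trivially on the others.

Let $U'$ be the unipotent radical of the stabilizer of $V_{N+1} \subset \dots \subset V_r$. Then $U = U_{N+1} U'$, and $\cP$ normalizes $(U', \psi)$. At the finite places prime to $p v_0$ we use the hyperspecial subgroup stabilizing $\oplus \mathfrak{d}^{i-r-1} e_i$; the character of $U$ is unramified for it.

Given $X$, which we may assume large, let $m$ be maximal such that $Q = p^{2m[E:\Q]}$ satisfies $Q^{N^2+N+1} \le X^{1/1000}$. Then
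\begin{equation}\label{eq_sizes} X^{3N} \ll Q^{r-N}. \end{equation}
Choose a Hecke character of $\Q$ of $p$-power order, unramified outside $p$, whose $p$-component sends $1+y$ to $\psi_p(-p^{-2m} y)$ for $y \in p^m \Z_p$. Let $\chi$ be its composite with the norm from $E$.

\subsection{The places above $p$} Let $u = v v^c$ be a place of $F$ above $p$. Identify $G(F_u)$ with $\GL_M(\Q_p)$ so that $\psi$ becomes the standard character. Then $\GL_N(E_u)$ is the product of the two diagonal corner blocks, the second being embedded by an inverse transpose.

Fix a monic $P_0 \in \Z_p[\mathsf{X}]$ of degree $M$, irreducible modulo $p$, with no term in $\mathsf{X}^{M-1}$. For $\alpha = \pm 1$ consider the basis of $\Z_p[\mathsf{X}]/(P_0)$ whose $i$-th member is
\begin{itemize}
\item $(\mathsf{X}-\alpha)^{i-1}$ for $i \le N+1$;
\item $\mathsf{X}^{i-1}$ for $N+1 < i \le M-N$;
\item the quotient on dividing $P_0$ by $(\mathsf{X}+\alpha)^{M+1-i}$, for $i > M-N$.
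\end{itemize}
Let $\beta_\alpha$ be the matrix of multiplication by $\mathsf{X}$. Below the diagonal it has ones on the subdiagonal and zeros elsewhere. On and above the diagonal, its two corner blocks agree with the scalars $\alpha$ and $-\alpha$. We have $\beta_{-1} = n_0 \beta_1 n_0^{-1}$ for some $n_0 \in U(\Z_p)$.

Put $K_m = 1 + p^m M_M(\Z_p)$, $t = \diag(p^{2mi})_i$ and $J = t K_m t^{-1}$. The character
\[ \theta_\alpha(t k t^{-1}) = \psi_p(p^{-2m} \tr \beta_\alpha (k-1)) \]
of $J$ is trivial on scalars and agrees with $\psi$ on $U \cap J$. Put
\[ \ell = (\beta_1 + 1)^N (\beta_1 - 1)^{-N}, \qquad g_0 = t n_0 \ell t^{-1}. \]

\begin{lemma}\label{lem_deep}
Let $\tau$ be an irreducible smooth representation of $\PGL_M(\Q_p)$ containing $\theta_\alpha$.
\begin{enumerate}
\item The $\theta_\alpha$-eigenspace is a line $\C a$. The restriction of the Whittaker function $W_a$ to $\GL_N(E_u)$ is supported on $U_N (J \cap \GL_N)$. There it is a non-zero multiple of the complex conjugate of $(\chi^\alpha \circ \det) W_v W_{v^c}$.
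\item If $\alpha = 1$, then $\tau(g_0) a$ is a $\theta_{-1}$-eigenvector, and
\[ \varepsilon(s, \Pi_v \otimes \tau \otimes \chi, \psi) \, \varepsilon(s, \Pi_{v^c} \otimes \tau^\vee \otimes \chi, \psi) = c \, p^{-4mMNs} \, W_a(g_0)/W_a(1). \]
Here $c$ is independent of $\tau$ and $s$, and $\log |c| = O(m)$.
\item The lower left $N \times N$ minors of $\ell$ and $\ell^{-1}$ are units.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L = \Q_p[\beta_\alpha]$. By \cite{Cry84}, $\tau$ is compactly induced from a character $\vartheta$ of $t L^\times K_m t^{-1}$ extending $\theta_\alpha$, and the eigenspace is a line. Suppose that $\lambda k \in L^\times K_m$ preserves $V_r \subset V_{r+1}$ and acts trivially on the quotient. Then $\lambda$ is a unit. Moreover $\lambda \equiv 1 \bmod p^m$, for otherwise the leading term of $\lambda - 1$, which is invertible, would map $V_{r+1}$ into $V_r$ modulo $p$. It follows first that $\psi$ and $\vartheta$ agree where both are defined. Hence $W_a$ is a multiple of the function $\psi \cdot \vartheta$ supported on $U t L^\times K_m t^{-1}$. It follows next that this set meets $\GL_N(E_u)$ in $U_N (J \cap \GL_N)$. The lower triangular part of $J \cap \GL_N$ is integral, and $\theta_\alpha = \chi^{-\alpha} \circ \det$ on it. This proves (1).

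For (2), let $\nu$ be an unramified character. Apply the Godement--Jacquet functional equation \cite{GJ72} for $\tau \otimes \chi \nu$ to the function on $J$ inverse to $\theta_1 \cdot (\chi \circ \det)$. Its Fourier transform is $\psi_p \circ \tr$ times a multiple of the characteristic function of $zJ$, where $z = p^{-2m} t (\beta_1 - 1) t^{-1}$. Both integrands are constant, and we obtain
\[ \varepsilon(s, \tau \otimes \chi \nu, \psi) = \psi_p(\tr z) \, \vartheta(z)^{-1} \, (\chi \nu)(\det z)^{-1} \, p^{2mM(1/2-s)}. \]
For $\tau^\vee$ replace $(\beta_1, \vartheta)$ by $(-\beta_1, \vartheta^{-1})$. So the product in (2) depends on $\tau$ only through $\vartheta(t \ell t^{-1})$, as does $W_a(g_0)/W_a(1)$.

For (3), work modulo $p$, and note that $V_i$ is the space of polynomials of degree less than $i$. If $\ell y = y'$ with $y \in V_N$ and $y' \in V_{M-N}$, then $(\mathsf{X}+1)^N y = (\mathsf{X}-1)^N y'$ as polynomials. So $y = 0$. The same argument applies to $\ell^{-1}$.
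\end{proof}

\subsection{The test function} Define $f = \otimes f_u$ on $Z(\A_F) \backslash G(\A_F)$ as follows. Above $p$, $f_u$ is $\theta_1$ on $ZJ$ and zero elsewhere. At the other finite places $u \neq v_0$, it is the characteristic function of $Z$ times the hyperspecial subgroup. At $v_0$ and $\infty$ it is a matrix coefficient $\langle \tau_u(g) a_u, a_u \rangle$, chosen as follows.
\begin{itemize}
\item $\tau_{v_0}$ is a supercuspidal representation of $\PGL_M(F_{v_0})$ whose parameter is irreducible on inertia. The Whittaker function of $a_{v_0}$ is non-zero at $1$, and on $\GL_N$ it is supported on elements of unit determinant. Such a vector exists because the restrictions of Whittaker functions to $\cP$ include all those of compact support modulo $U_{N+1}$ \cite{BZ76}.
\item $\tau_\infty$ is a generic discrete series representation with trivial central character, whose parameter is far from the walls. The vector $a_\infty$ is $K$-finite, with Whittaker function non-zero at $1$.
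\end{itemize}
Write $W_a$ for the product of these Whittaker functions. At these places
\begin{equation}\label{eq_bessel} \int_U f(x^{-1} n g) \psi^{-1}(n) \, dn = c \, W_a(g) \overline{W_a(x)}, \qquad c \neq 0; \end{equation}
see \cite[Chapter 15]{Wal92} for the archimedean case. By moving away from the walls we can arrange that $f_\infty(g) \ll \|g\|^{-A_1}$, with $A_1$ as large as we please \cite{Mil77}. By (\ref{eq_bessel}), $W_a$ then decays to a correspondingly high order in every direction of the torus.

Below, $B$ denotes constants which may depend on $\Pi$, $p$ and $M$, but not on $\tau_\infty$ or $X$. Put $R = Q^\delta$, where $\delta > 0$ is small in terms of the same data. We choose $\tau_\infty$ last, and implied constants may depend on it.

\subsection{The spectral side} Let $x = n(b) h_0$ satisfy the hypotheses of Proposition \ref{prop_key}(2). We may take $b$ in a fixed compact set. Put $Y = |\det h_0|^{-1}$ and
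\[ \phi(g) = \int_{U'(F) \backslash U'(\A_F)} \sum_{\gamma \in Z(F) \backslash G(F)} f(x^{-1} u^{-1} \gamma g) \psi(u) \, du, \qquad \phi^*(g) = \phi(g g_0), \]
where $g_0$ is placed at every place above $p$. Then $\phi$ is a finite sum of cusp forms $\phi_\tau$, each a pure tensor built from the $a_u$, spherical vectors and $\theta_1$-eigenvectors. The base change $\tau$ of the representation containing $\phi_\tau$ has trivial central character, and is as in Definition \ref{def_admissible}.

Put $\kappa = (M-N)/2$. Choose $W_{S_0} \in C_c^\infty(U_N \backslash \GL_N(E_{S_0}), \psi^{-1})$ so that the entire function
\[ \mathcal{Z}(s) = \int_{U_N \backslash \GL_N(E_{S_0})} W_a(h) W_{S_0}(h) |\det h|^{s-\kappa} \, dh \]
is not zero. Put $W = W_{S_0} \prod_{v \notin S_0} (\chi_v \circ \det) W_v$. Define $W^*$ in the same way from $\Pi^{c,\vee}$ and $\chi^{-1}$. Writing $W_\phi$ for the Whittaker coefficient of $\phi$ along $U$, set
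\[ I(s) = \int_{U_N(\A) \backslash \GL_N(\A)} W_\phi(h) W(h) |\det h|^{s-\kappa} \, dh, \]
and define $I^*(s)$ from $\phi^*$ and $W^*$. For some $\sigma_0 \le B$, the integrals of $|W| |\det|^{\sigma_0-\kappa}$ and $|W^*| |\det|^{\sigma_0-\kappa}$ converge.

Let $u \nmid p v_0$ be a finite place. By the Casselman--Shalika formula \cite{CS80} and the Cauchy--Littlewood identities, the local integral at $u$ is $L_u(s, \Pi \otimes \tau \otimes \chi) D_u(s)$, where
\[ D_u = \prod_{i,j} (1 - y_{v,i} y_{v^c,j}) \text{ if } u = v v^c, \qquad D_u = \prod_i (1 - y_{v,i}) \prod_{i<j} (1 - y_{v,i} y_{v,j}) \text{ if } u = v. \]
Here the $y_{v,i}$ are the eigenvalues of $\chi_v(\varpi) q_v^{-s} A_v$. The product $D(s)$ of the $D_u$ is independent of $\tau$. We may assume that $D^{\pm 1}$ converge absolutely for $\Re s \geq \sigma_0$, uniformly in $\chi$, and likewise for the analogue $D^*$.

By Lemma \ref{lem_deep}(1), the contribution of $\phi_\tau$ to $I(s)$ is a constant times $\mathcal{Z}(s) D(s) L(s, \Pi \otimes \tau \otimes \chi)$. The contribution to $I^*(s)$ has the same form, with $D^*$ and the dual $L$-function, and an extra factor $W_a(g_0)/W_a(1)$ from each place above $p$.

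Let $\mathfrak{g}(s)$ be the product of the local factors away from $p$ in the functional equation of $\Pi \otimes \tau \otimes \chi$. It is independent of $\tau$, because $\tau$ is fixed at $S_0$ and is unramified with trivial central character at the other places. Also $\mathfrak{g}(1-s)$ is holomorphic for $\Re s \geq \sigma_0$, with polynomial growth on vertical lines uniformly in $\chi$.

Let $D_R$ be the Dirichlet polynomial consisting of the terms of $D$ of index at most $R$. Put
\[ H(s) = e^{s^2} \mathcal{Z}(1-s) \frac{D_R(s)}{D(s)}, \qquad H^*(s) = e^{(1-s)^2} \mathcal{Z}(1-s) \, \mathfrak{g}(1-s) \frac{D_R(1-s)}{D^*(s)}. \]
For each $\tau$, move the contour from $\sigma_0$ to $1 - \sigma_0$, and apply the functional equation and Lemma \ref{lem_deep}(2). Summing over $\tau$ gives
\[ \int_{(\sigma_0)} I(s) H(s) Y^s \, ds = c \int_{(\sigma_0)} I^*(s) H^*(s) (Q^{MN}/Y)^s \, ds, \qquad |c| \le Q^B. \]
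Write $\eta(y) = \int_{(\sigma_0)} H(s) y^s ds$, and define $\eta^*$ from $H^*$. The identity reads $\mu = c \mu^*$, where
\begin{align*}
\mu &= \int W_\phi(h) W(h) |\det h|^{-\kappa} \, \eta(Y |\det h|) \, dh, \\
\mu^* &= \int W_{\phi^*}(h) W^*(h) |\det h|^{-\kappa} \, \eta^*(Q^{MN} Y^{-1} |\det h|) \, dh.
\end{align*}

\subsection{The geometric side} Insert the definition of $\phi$. Then $\mu$ is a sum over $\gamma$ of integrals of $f(g)$, and $\mu^*$ is a similar sum of integrals of $f(g g_0)$, where
\[ g = x^{-1} u^{-1} \gamma n h, \qquad u \in U'(\A_F), \quad n \in U(\A_F). \]
We first truncate. The number of $\gamma$ for which $g$ lies in the support and $\|g_\infty\| \le T$ is $\ll (TQ)^B$, uniformly in $n$ and $h$. Indeed, the quotient of two such $\gamma$ has height $\ll (TQ)^B$ modulo the centre. Also, for every $\sigma \geq \sigma_0$,
\[ \eta(y) \ll_\sigma y^\sigma, \qquad \eta^*(y) \ll_\sigma R^B (Ry)^\sigma. \]
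Hence the terms with $\|g_\infty\| > R$, or with the argument of $\eta$ or $\eta^*$ less than $R^{-2}$, contribute $\ll Q^B R^{-A_1}$, even in absolute value. We call the other terms \emph{essential}.

\begin{lemma}\label{lem_dual}
The sum $\mu^*$ has no essential terms.
\end{lemma}
\begin{proof}
Consider the block of $g$ in its last $N+1$ rows and first $N$ columns. It is the map $V_N \to V/V_{N+1}^\perp$ induced by $g$. The conjugates of its maximal minors form a vector $y(g) \in V_{N+1}$, orthogonal to $g V_N$, and
\[ y(g) = \det(h_0) \, \overline{\det(h)} \; x^{-1} y(\gamma). \]
Above $p$ we have $g \in Z t K_m \ell^{-1} n_0^{-1} t^{-1}$. By Lemma \ref{lem_deep}(3) the last coordinate of $y(g)$ is non-zero there. So $y(\gamma)$ is a non-zero multiple of $(\rho, 1)$ for some $\rho \in E^N$. For an essential term, therefore,
\[ \|y(g)\| = Y^{-1} |\det h| \hgt(h_0^{-1}(\rho - b)) \geq Q^{-MN} R^{-2} X^{1/1000}. \]
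On the other hand, conjugation by $t$ multiplies the $(i,j)$ entry by $p^{2m(i-j)}$. This gives $\|y(g)\| \ll R^B Q^{-N(M-N)+N}$. Hence $X^{1/1000} \ll R^B Q^{N^2+N}$, which contradicts the choice of $Q$.
\end{proof}

\begin{lemma}\label{lem_main}
The total contribution to $\mu$ of the essential terms with $\gamma \notin Z(F) \cP(E) U'(F)$ is zero.
\end{lemma}
\begin{proof}
We first show that an essential term has $\gamma V_r = V_r$. Put $e = e_1 \wedge \dots \wedge e_r$. Decompose $\wedge^r V$ into the weight spaces of the centre of the Levi subgroup of $\GL_M$ of type $(N, 1, \dots, 1, N)$. Suppose $\gamma V_r \neq V_r$. Choose a non-zero component $\xi$ of $\gamma e$ whose weight is as far as possible from that of $e$. It is unchanged by $u$ and $n(b)$, so the corresponding component of $ge$ is $\det(h) h_0^{-1} \xi$.

Above $p$, the coefficient of $e_I$ in $ge$ is divisible by $p^{2m d(I)}$, up to the centre, where $d(I) = \sum_{i \in I} i - \sum_{i \le r} i$. There are two cases.
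\begin{itemize}
\item The weight space is spanned by an $e_I$ with $I$ containing the first $N$ indices and none of the last $N$. Then $h_0$ acts by its determinant and $d(I) \geq 1$, so $R^{-2} \ll R^B Q^{-1}$.
\item Otherwise $d(I) \geq r+1-N$ throughout the weight space, so $R^{-2} X^{-3N} \ll R^B Q^{-(r+1-N)}$.
\end{itemize}
Both are impossible, the second by (\ref{eq_sizes}).

Multiplying by $Z(F)$, we may now suppose that $\gamma$ acts trivially on $V_{r+1}/V_r$. The double coset $U'(F) \gamma U(F)$ contributes zero unless $\psi(u) = \psi(\gamma^{-1} u \gamma)$ on $U' \cap \gamma U \gamma^{-1}$, so assume this. Let $N < i \le r$, and suppose that $\gamma$ preserves $V_i \subset \dots \subset V_{r+1}$ and acts trivially on the successive quotients. Then it normalizes the unipotent radical attached to this flag, which lies in $U'$, and preserves $\psi$ on it. So it fixes the $i$-th coordinate function on $V_i$. Thus it preserves $V_{i-1}$ and acts trivially on $V_i/V_{i-1}$. Descending induction gives $\gamma \in \cP(E) U'(F)$.
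\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_key}]
By the two lemmas, the part of $\mu$ with $\gamma \in \cP(E) U'(F)$ is $\ll Q^B R^{-A_1}$. That part unfolds to
\[ \int_{(\sigma_0)} H(s) Y^s \sum_{\gamma \in U_N(E) \backslash \GL_N(E)} \mathcal{W}(\gamma x, s) \, ds, \]
where
\[ \mathcal{W}(x,s) = \int_{U_N(\A) \backslash \GL_N(\A)} \int_{U(\A_F)} f(x^{-1} n h) \psi^{-1}(n) W(h) |\det h|^{s-\kappa} \, dn \, dh. \]
This is a product of local factors, which we compute.
\begin{itemize}
\item At $S_0$ the factor is $c \, \overline{W_a(x)} \mathcal{Z}(s)$, by (\ref{eq_bessel}).
\item At a finite place $v$ prime to $p v_0$ it is $\chi_v(\det h_0) |\det h_0|_v^{s+\kappa} W_v(x)$, by the Iwasawa decomposition.
\item Above $p$, $f_u$ is a finite sum of matrix coefficients of $\theta_1$-eigenvectors. By Lemma \ref{lem_deep}(1), the factor is a positive volume times $\chi(\det h_0) W_v(x) W_{v^c}(x)$ if $h_0 \in U_N (J \cap \GL_N)$, and is zero otherwise.
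\end{itemize}
The hypotheses on $x$ are unchanged on replacing $x$ by $xk$ with $k \in \GL_N(\cO_E \otimes \Z_p)$. Average over $k$ against $\chi^{-1}(\det k)$. This removes the restriction on the support above $p$, at the cost of a positive constant $\gg Q^{-B}$. Put
\[ \Theta(x,s) = \sum_\gamma \overline{W_a(\gamma x)} \, |\det \gamma h_0|_\infty^{-s-\kappa} \, W^{S_0}(\gamma x). \]
The product formula for $\chi$ and $|\cdot|$ now gives
\begin{equation}\label{eq_final} \int_{(\sigma_0)} e^{s^2} \mathcal{Z}(s) \mathcal{Z}(1-s) \frac{D_R(s)}{D(s)} \, \Theta(x,s) \, ds \ll Q^B R^{-A_1}. \end{equation}

Fix $\sigma_1$ large, and take $A_1$ large in terms of $\sigma_1$. For $\sigma_0 \le \Re s \le \sigma_1$, the archimedean factor of $\Theta(x,s)$ still decays to high order on the torus. The usual gauge estimate (cf.\ \cite[\S 6]{CPS94}) bounds the series by an absolutely convergent Eisenstein series independent of $\sigma_1$, and so by $O(\|h_0\|^B)$. On $\Re s = \sigma_1$ we have $D_R/D = 1 + O(R^{\sigma_0 - \sigma_1})$. So we may replace $D_R/D$ by $1$ in (\ref{eq_final}), with an error $\ll Q^B R^{-\sigma_1}$. The left side becomes $\Theta(x)$, with
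\[ \cB(n(b)h) = \overline{W_a(n(b)h)} \int_{(\sigma_0)} e^{s^2} \mathcal{Z}(s) \mathcal{Z}(1-s) |\det h|_\infty^{-s-\kappa} \, ds. \]
This function does not depend on $X$. Taking $\sigma_1$ large enough proves (2), and (1) is clear. The last integral is a non-zero real analytic function of $|\det h|_\infty$, so $\cB \neq 0$. Finally, the Whittaker coefficient of $\Theta$ along $U_{N+1}$ is $\cB W^{S_0}$, as in \cite[\S 6]{CPS94}. So $\Theta \neq 0$.
\end{proof}

\section{Point masses}\label{sec_masses}

Call a place $v \notin S_0$ \emph{spherical} if $v \nmid p$ and $\Pi_v$ is unramified. For such $v$, $W_v(h)$ is the spherical Whittaker function of $\Pi_v$, multiplied by the condition that the last row of $h$ lie in the dual of $\Lambda_v$.

Consider a double coset $\sqcup \, k \mathrm{Aut}(\Lambda_v)$ with $k \Lambda_v \subset \Lambda_v$, and let $\lambda$ be its eigenvalue on $\Pi_v$. Orthogonality of characters gives
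\begin{equation}\label{eq_hecke} \lambda \, \Theta(x) = \sum_k |\det k|_v \sum_{b \in \Lambda_v / k \Lambda_v} \Theta(x n(b) k). \end{equation}

Fix a spherical place $w \nmid \mathfrak{d}$, with uniformizer $\varpi$ and residue cardinality $q$. Take $A$ large in terms of $\Pi$ in Proposition \ref{prop_key}, and put
\[ \Theta_j(x) = (q^N \det A_w)^{-j} \, \Theta(x \varpi^j), \]
where $\varpi$ is viewed in the centre of $\GL_N(E_w)$.

\begin{lemma}\label{lem_limit}
For $h \in \GL_N(\A)$ and $b \in \A^N$ with $b_w = 0$, the limit $\theta_b(h) = \lim_j \Theta_j(h n(b))$ exists. It is a continuous function of moderate growth on $\GL_N(E) \backslash \GL_N(\A)$. It is non-zero for some $b$. It vanishes if $b_v \notin \Lambda_v$ for some spherical $v$.
\end{lemma}
\begin{proof}
Let $b \in \A^N$ be arbitrary. By (\ref{eq_hecke}) with $k = \varpi$, the formula
\[ \cD(z + \varpi^j \cO_w^N) = \Theta_j(h n(b + z)) \]
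defines a distribution on $\cO_w^N$. Suppose that $q^j$ exceeds a large fixed power of $2 \|h\| \hgt(b)$. Put
\[ \cR_j = \{ \rho \in h^{-1} E^N : \hgt(b - \rho) < q^{j/100} \}, \qquad z_\rho = (\rho - b)_w. \]
By the product formula, the points $z_\rho$ with $\rho \in \cR_j$ are at least $q^{-j/10}$ apart. Apply Proposition \ref{prop_key} with $X = q^{10j}$. It shows that $\cD$ is $O(q^{-(2N+1)j})$ on any ball of radius $q^{-j}$ which is not within $q^{-99j/100}$ of one of these points.

Use this with $2j$ in place of $j$. Write $B_j(\rho)$ for the ball of radius $q^{-j}$ about $z_\rho$, and let $\rho$ run over the elements of $\cR_{2j}$ with $z_\rho \in \cO_w^N$. These balls are disjoint. Cutting into balls of radius $q^{-2j}$, we find
\begin{align}
\cD(B_j(\rho)) - \cD(B_{j+1}(\rho)) &\ll q^{-(N+1)j}, \label{eq_cauchy} \\
\cD(\cO_w^N) - \textstyle\sum_\rho \cD(B_j(\rho)) &\ll q^{-(N+1)j}. \label{eq_atoms}
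\end{align}
If $b_w = 0$, then (\ref{eq_cauchy}) with $\rho = 0$ shows that the limit exists, locally uniformly. It differs by $O(1)$ from the term with the least permitted $j$, which gives moderate growth.

In general, $\cD(B_j(\rho)) = \theta_{b + z_\rho - \rho}(h) + O(q^{-(N+1)j})$. There are at most $q^{Nj}$ terms in (\ref{eq_atoms}). So if all the limits vanished, we would have $\Theta(h n(b)) = \cD(\cO_w^N) = 0$ for all $h$ and $b$, which is false.

Finally, suppose that $b_w = 0$ and $b_v \notin \Lambda_v$. Let $i$ be minimal with $q_v^i \geq q^j$. By (\ref{eq_hecke}) with $k = \varpi_v^i$, the value $\Theta_j(h n(b))$ is a combination, with total weight $\ll q^{O(j)}$, of values $\Theta(h n(b+z) \varpi^j \varpi_v^i)$ with $z \in \Lambda_v$. For large $j$ and all $\rho \in h^{-1} E^N$ we have
\[ \hgt(\varpi^{-j} \varpi_v^{-i} (b + z - \rho)) \geq q^{j/100}. \]
For $\rho = 0$ this is forced by the place $v$, and for $\rho \neq 0$ by the product formula. Proposition \ref{prop_key} with $X = q^{10j}$ shows that $\Theta_j(h n(b)) \to 0$.
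\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_E}]
Choose $b$ with $\theta = \theta_b \neq 0$. Since $\Theta$ is right invariant under $n(\Lambda_v)$, we may assume that $b_v = 0$ for all spherical $v$. Let $v \neq w$ be spherical, and pass to the limit in (\ref{eq_hecke}). By Lemma \ref{lem_limit}, only the zero class in $\Lambda_v / k \Lambda_v$ survives. So $\theta$ is a Hecke eigenfunction at $v$, with the eigenvalues of $\Pi_v \otimes |\cdot|^{-1}$.

We do not know that $\theta$ is finite under the centre of the enveloping algebra, so we argue directly. After a convolution at infinity we may assume that $\theta$ is smooth, of uniform moderate growth. Choose a standard parabolic subgroup, with Levi subgroup $\prod_{i=1}^d \GL_{N_i}$, minimal among those along which $\theta$ has a non-zero constant term. This constant term is cuspidal. So a translate of it pairs non-trivially with a cuspidal representation $\otimes \sigma_i$, unramified at the spherical $v \neq w$.

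The pairing is a non-zero continuous function $c$ on the split centre $\R^d$. In the unitary normalization it satisfies
\[ \prod_i \det(\mathsf{X} - t_{i,v} T_{i,v}) \, c = \det(\mathsf{X} - q_v A_v) \, c. \]
Here $t_{i,v}$ is the Satake parameter of $\sigma_i$, and $T_{i,v}$ is translation in the $i$-th coordinate by a fixed multiple of $\log q_v$. In particular, $c$ is killed by a non-zero polynomial in each $T_{i,v}$.

Use two places of different residue characteristics. The translates of $c$ under a dense subgroup of $\R^d$ then span a finite-dimensional space. This space is stable under all translations, so it contains a character. That character satisfies the same equations. Hence $\Pi_v$ is the local component of $\boxplus \, \sigma_i |\cdot|^{z_i}$ at every spherical $v \neq w$, for suitable $z_i \in \C$.

The auxiliary data $v_0$, $p$, $w$ can be chosen to avoid any given place. Strong multiplicity one completes the proof.
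\end{proof}

\section{Tensor products}\label{sec_tensor}

\begin{prop}\label{prop_descent}
Let $E$ be an unramified CM field, $K/E$ a Galois CM extension, and $\Pi$ a family over $E$ which is tempered almost everywhere. Suppose that for each intermediate field $L$ with $K/L$ soluble, $\Pi|_L$ agrees with a cuspidal representation $\Pi_L$ at the infinite places and almost all finite places. Then $\Pi$ agrees almost everywhere with a cuspidal representation $\Pi'$, and $\Pi'_v \approx \Pi_v$ for $v | \infty$.
\end{prop}
\begin{proof}
By Brauer's theorem, write $1 = \sum n_i \Ind_{L_i/E} \chi_i$, with $K/L_i$ soluble and $\chi_i$ a character of $\Gal(K/L_i)$. The family $\Ind_{L_i/E}(\Pi_{L_i} \otimes \chi_i)$ is admissible. Indeed, Theorem \ref{thm_F} and soluble descent identify its twists with Rankin--Selberg products over $L_i$. By Theorem \ref{thm_E} it agrees almost everywhere with an isobaric representation. The constituents are unitary, by temperedness.

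So $\Pi = \sum m_j \Sigma_j$ almost everywhere, with $m_j \in \Z$ and the $\Sigma_j$ distinct, unitary and cuspidal. We compute in two ways the order of the pole at $s=1$ of the partial $L$-function of $\Pi \otimes \Pi^\vee$. It is $\sum m_j^2$. It is also $\sum_{\chi_i = 1} n_i = 1$, because the cuspidality of $\Pi_K$ shows that $\Pi_{L_i} \otimes \chi_i \not\cong \Pi_{L_i}$ for $\chi_i \neq 1$. As $\Pi$ has positive rank, it is a single $\Sigma_j$. The last assertion follows from Lemma \ref{lem_arch}.
\end{proof}

\begin{prop}\label{prop_polarized}
Let $E$ be an unramified CM field, and let $\tau, \tau'$ be RACSDC of odd prime degrees. Suppose that $\tau$ is totally ramified at some place, and that $\tau'$ is totally ramified at a place where $\tau$ is unramified. If $r_{\tau,\iota} \otimes r_{\tau',\iota}$ is Hodge--Tate regular, then $\tau \otimes \tau'$ is the family of a RACSDC representation.
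\end{prop}
\begin{proof}
Let $\rho$ be the twist of $r_{\tau,\iota} \otimes r_{\tau',\iota}$ corresponding to $\tau \otimes \tau'$, for a large prime $l$. It is Fontaine--Laffaille. Its reduction is irreducible on $G_{E(\zeta_l)}$: the second inertia group shows that a subrepresentation has the form $Y \otimes \overline{r}_{\tau',\iota}$, and the first shows that $Y$ is zero or everything.

By \cite[Corollary 4.5.2]{BLGGT}, $\rho$ becomes automorphic over a Galois CM extension over which it remains irreducible. By soluble descent, Proposition \ref{prop_descent} applies. The resulting cuspidal representation is regular algebraic and conjugate self-dual. Its Galois representation is $\rho$, so it has the required parameter at every place.
\end{proof}

The following patching argument is a variant of the one in \cite[\S 3.6]{Ram00}.

\begin{lemma}\label{lem_quadratic}
Let $F$ be a CM or totally real field, and $\Pi$ a family over $F$. If $\Pi|_E$ is automorphic up to monodromy for every unramified CM field $E$ soluble over $F$, then so is $\Pi$.
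\end{lemma}
\begin{proof}
Suppose first that $F$ is CM. Let $d \in F^+$ be totally positive, and such that $\sqrt{d}$ generates $F$ over $F^+$ locally at each finite place ramified in $F/F^+$. Then $F(\sqrt{d})$ is an unramified CM field. Its quadratic character $\eta$ over $F$ can be chosen trivial at any given finite set of finite places, and ramified at some further place.

By automorphic induction, $\Pi \oplus \Pi \eta$ corresponds to an isobaric representation $I_\eta$. Fix one character $\eta_1$, and let $\mathcal{C}$ be the set of cuspidal constituents of $I_{\eta_1}$. Take $\eta$ ramified at a place where $I_{\eta_1}$ is not, so that $\mathcal{C}$ and $\mathcal{C} \eta$ are disjoint. We have
\[ I_\eta \boxplus I_\eta \eta_1 = I_{\eta_1} \boxplus I_{\eta_1} \eta, \qquad I_\eta \eta = I_\eta. \]
Hence $I_\eta = \Pi_\eta \boxplus \Pi_\eta \eta$, where $\Pi_\eta$ is a sum of members of $\mathcal{C}$. The representation $\Pi_\eta$ has the required local behaviour at infinity and wherever $\eta$ is locally trivial. There are only finitely many possibilities for $\Pi_\eta$, so one of them works at all places.

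If $F$ is totally real, repeat the argument with the CM quadratic extensions of $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_D}]
By Lemma \ref{lem_quadratic} we may work over an unramified CM field $E$. We may assume that $\pi$ and $\sigma$ are unitary and cuspidal.

Let $\tau$ be RACSDC of odd prime degree $M$, totally ramified at some place. By Proposition \ref{prop_polarized}, the twists $\pi \otimes \tau \otimes \tau' \otimes \chi$ of Definition \ref{def_admissible} are Rankin--Selberg products, so $\pi \otimes \tau$ is admissible. Theorem \ref{thm_E} and Lemma \ref{lem_finite} give an isobaric representation $\pi \boxtimes \tau$ with $(\pi \boxtimes \tau)_v \approx \pi_v \otimes \tau_v$, except possibly at inert places. An inert place becomes split, with the same completion, in a suitable quadratic CM extension of $E$. Applying the same argument over that extension removes the exception.

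For any $\varepsilon > 0$, Rankin--Selberg theory provides infinitely many $v$ at which the Satake eigenvalues of $\pi$ have absolute value between $q_v^{-\varepsilon}$ and $q_v^{\varepsilon}$. Considering central characters, we see that the constituents of $\pi \boxtimes \tau$ are unitary. So its local components are generic. The parameter $\pi_v \otimes \tau_v$ is also generic, because $\tau_v$ is tempered. Hence $(\pi \boxtimes \tau)_v \cong \pi_v \otimes \tau_v$ at every finite place.

Now suppose that $M > n$ and that $\tau$ is totally ramified at a place where $\pi$ is unramified. The component at that place shows that each constituent of $\pi \boxtimes \tau$ has degree at least $M$. Therefore $\sigma \otimes \chi \otimes (\pi \boxtimes \tau)$ is nice, and so is $\pi \otimes \sigma \otimes \tau \otimes \chi$. Thus $\pi \otimes \sigma$ is admissible. We conclude by Theorem \ref{thm_E} and Lemma \ref{lem_finite}, treating the inert places as before.
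\end{proof}

\section{Symmetric powers}\label{sec_sym}

\begin{proof}[Proof of Theorem \ref{thm_A} and Corollary \ref{cor_B}]
By Theorem \ref{thm_D}, multiplication by $\pi$ and by $\pi^\vee$ are defined on the free abelian group on the cuspidal representations. All constituents obtained by iterating these operations on the trivial character are unitary, by the argument with central characters given above. Declare them to be orthonormal. Comparing poles of Rankin--Selberg $L$-functions shows that $\langle \pi x, y \rangle = \langle x, \pi^\vee y \rangle$.

Put $T_{-1} = 0$ and $T_0 = 1$. Define $T_{n+1} = \pi T_n - T_{n-1}$ for $n$ even, and $T_{n+1} = \pi^\vee T_n - T_{n-1}$ for $n$ odd. By the Clebsch--Gordan formula,
\[ T_{n,v} \approx \Sym^n \pi_v \otimes \omega_{\pi,v}^{-\lfloor n/2 \rfloor} \quad \text{for all } v. \]
We first show that $T_n$ has non-negative coefficients. Form a bipartite graph on two copies of the set of constituents, joining $\sigma$ in the first to $\rho$ in the second by $m_{\sigma \rho} = \langle \pi \sigma, \rho \rangle$ edges. Let $\Gamma$ be the connected component of the trivial character in the first copy. Write $d_\sigma$ for the degree of $\sigma$. Since $\sum_\rho m_{\sigma \rho} d_\rho = 2 d_\sigma$ and $\sum_\sigma m_{\sigma \rho} d_\sigma = 2 d_\rho$, we have
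\[ \mathfrak{q}(x,y) := \langle x,x \rangle + \langle y,y \rangle - \langle \pi x, y \rangle = \frac{1}{2} \sum_{\sigma,\rho} m_{\sigma \rho} d_\sigma d_\rho \Big( \frac{x_\sigma}{d_\sigma} - \frac{y_\rho}{d_\rho} \Big)^2. \]
So $\mathfrak{q} \geq 0$, and a non-zero vector on $\Gamma$ with $\mathfrak{q} = 0$ has full support.

Two consecutive $T_n$ form a vector $z$ on $\Gamma$. The recursion preserves $\mathfrak{q}$, so $\mathfrak{q}(z) = 1$. Write $z = z^+ - z^-$, with $z^\pm \geq 0$ of disjoint supports. Then $\mathfrak{q}(z^+) + \mathfrak{q}(z^-) \le 1$, so one of $z^\pm$ is zero. It is $z^-$, as $T_n$ has positive degree. We define $\Sym^n \pi = T_n \otimes \omega_\pi^{\lfloor n/2 \rfloor}$.

Let $v$ be finite. If $\pi_v$ is not tempered, then after a twist of $\pi$ it is unramified. By Theorem \ref{thm_D} every $T_{n,v}$ is then unramified. The Jacquet--Shalika bound gives $|\alpha|^n < q_v^{1/2}$ for each Satake eigenvalue $\alpha$ of $\pi_v$ and all $n$, a contradiction. This proves Corollary \ref{cor_B}. Now $\Sym^n \pi_v$ and $(\Sym^n \pi)_v$ are both generic, so they are isomorphic.

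Let $v$ be infinite, with $\pi_v$ tempered. On $\C^\times$, the parameter $\Sym^n \pi_v$ is a sum of characters $z^{a_i} \overline{z}^{b_i}$ with $b_i = -\overline{a_i}$. That of $(\Sym^n \pi)_v$ is obtained by pairing the $a_i$ with the $b_j$ in some way. Each pair satisfies $a_i - b_j \in \Z$, and $|\Re(a_i + b_j)| < 1$ because the representation is unitary and generic. Since $\Re(a_i + b_j)$ is then an integer, it is zero, and $b_j = b_i$. So the parameters agree on $\C^\times$.

If $v$ is real, their difference $\delta$ is therefore a combination of terms $|\cdot|^{it}(1 - \mathrm{sgn})$. Assume by induction that the earlier $T_{k,v}$ are correct. Compare the functional equations of $T_n \boxplus T_{n-2}$ and of the corresponding Rankin--Selberg product, both untwisted and twisted by a finite order character which is odd at $v$ alone. This gives $\gamma(s,\delta) = \gamma(s, \delta \otimes \mathrm{sgn}) = \gamma(s,\delta)^{-1}$. So $\gamma(s,\delta)$ has no zeros or poles, and $\delta = 0$.

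Finally, let $\pi$ be a twist of a regular algebraic representation without CM. Then $\pi_\infty$ is tempered. The infinitesimal characters of the $T_n$ are unbounded, so $\Gamma$ is infinite. Hence $\mathfrak{q}$ is positive definite, and every finite connected subgraph of $\Gamma$ is a Dynkin diagram. As $T_0$ is a leaf, $\Gamma$ is $A_\infty$ or $D_\infty$. In the second case $\pi^\vee \pi$ would contain a non-trivial character, and $\pi$ would have CM. So $\Gamma = A_\infty$, and each $T_n$ is a single vertex.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_C}]
Let $\Pi$ be the family attached to $A$, in the unitary normalization. It is tempered everywhere. Let $E$ be an unramified CM extension of the base field. By potential modularity and soluble descent \cite[\S\S 6.5, 7]{ACC23}, Proposition \ref{prop_descent} applies to $\Pi|_E$. It yields a cuspidal representation of weight $0$, whose Galois representation is that of $A$. By \cite{Var24} and Corollary \ref{cor_B}, this representation agrees with $\Pi|_E$ at every place.

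By Lemma \ref{lem_quadratic}, $\Pi$ is automorphic up to monodromy. The corresponding representation is cuspidal, as its base change is. By Corollary \ref{cor_B} it agrees with $\Pi$ everywhere. Now apply Theorem \ref{thm_A}.
\end{proof}

\end{document}
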